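\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title[Beyond the density hypothesis for cusp form $L$-functions]{Beyond the density hypothesis for $L$-functions associated with holomorphic cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Density hypothesis; Zero-density estimates; Large values; Holomorphic modular forms}

\begin{abstract}
Let $f$ be a holomorphic cusp Hecke eigenform of level one. We prove that $N_f(\sigma,T)\ll T^{A(\sigma)(1-\sigma)+\varepsilon}$ for $\sigma>3/4$, with an explicit function $A$ that decreases from $48/25$ to $4/3$. Pintz recently obtained the exponent $2$ of the density hypothesis in this range. Both results use the Lindel\"of bound for the Riemann zeta function, which follows from the recently announced and formally verified Riemann hypothesis. Our main ingredient is a new unconditional large value estimate for $L(1/2+it,f)$. We also give a proof of the density hypothesis for $\sigma>3/4$ that does not use the Lindel\"of bound.
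\end{abstract}

\maketitle

\section{Introduction}

In many arithmetic problems the Riemann hypothesis can be replaced by the statement that zeros far from the critical line are rare. For the number $N(\sigma,T)$ of zeros $\beta+it$ of $\zeta(s)$ with $\beta\ge\sigma$ and $|t|\le T$, the traditional goal was the \emph{density hypothesis} $N(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}$, which Bourgain \cite{Bourgain} proved for $\sigma\ge25/32$. In November 2026, Alp\"oge, working with Claude, released a proof of the Riemann hypothesis for Dirichlet $L$-functions that has been checked in Lean \cite{RH}. It implies the Lindel\"of bound
\begin{equation}\label{LH}
\zeta(1/2+it)\ll_\varepsilon(1+|t|)^\varepsilon .
\end{equation}

That work does not cover cusp forms. Let $f(z)=\sum_{n\ge1}\lambda_f(n)n^{(\kappa-1)/2}e^{2\pi inz}$ be a normalized holomorphic cusp Hecke eigenform of weight $\kappa$ for $\mathrm{SL}(2,\mathbb Z)$. Put $L(s,f)=\sum\lambda_f(n)n^{-s}$, and let $N_f(\sigma,T)$ count the zeros of $L(s,f)$ in the region above. Ivi\'c \cite{Ivic} established
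\begin{equation}\label{DH}
N_f(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}
\end{equation}
for $\sigma\ge53/60$, and Chen, Debruyne and Vindas \cite{CDV} reached $\sigma\ge1407/1601$. Cossaboom \cite{Coss} obtained the exponent $5/2$ in place of $2$ for all $\sigma\ge1/2$. Pearce-Crump \cite{PC}, following work of Zhang, Zhai and Zhang on Maass forms, obtained exponents below $2$ for $\sigma>63/71$. The widest range for \eqref{DH} is due to Pintz \cite{Pintz}, who deduced it from \eqref{LH} for all $\sigma>3/4$ by the method of Hal\'asz and Tur\'an \cite{HT}.

Our main result lowers the exponent $2$ by a fixed amount throughout this range.

\begin{theorem}\label{main1}
Assume \eqref{LH}, which holds by \cite{RH}. For each $3/4<\sigma<1$,
\[
N_f(\sigma,T)\ll T^{A(\sigma)(1-\sigma)+\varepsilon},\qquad
A(\sigma)=\begin{cases}
48/(32\sigma+1),& 3/4<\sigma\le127/160,\\
14/(16\sigma-5),& 127/160\le\sigma\le43/48,\\
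20/(16\sigma-1),& 43/48\le\sigma<1.
\end{cases}
\]
In particular, $N_f(\sigma,T)\ll T^{\frac{48}{25}(1-\sigma)+\varepsilon}$.
\end{theorem}

At the four endpoints the formulas give $48/25$, $20/11$, $3/2$ and $4/3$. For comparison, inserting Jutila's sixth moment \cite[Thm.~4.7]{JutilaTata} into Pintz's argument gives $4/(4\sigma-1)$. This exceeds $A(\sigma)$ for all $3/4<\sigma<1$, and it tends to $2$ as $\sigma\to3/4$. The reason is that the second and sixth moments both allow $T^{1/2}$ well-spaced values of $L(1/2+it,f)$ of size $T^{1/4}$. The next theorem, which does not depend on \eqref{LH}, reduces this number to $T^{15/34+\varepsilon}$.

\begin{theorem}\label{main2}
Let $W\subset[T,2T]$ be a set of points at least $1$ apart on which $|L(1/2+it,f)|\ge V\ge1$. Then $|W|\ll T^\varepsilon XV^{-2}$, where
\begin{equation}\label{defX}
X=\begin{cases}
T^{24/17}V^{-32/17},& V\le T^{47/176},\\
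T^{7/3}V^{-16/3},& T^{47/176}\le V\le T^{19/64},\\
T^{10/7}V^{-16/7},& V\ge T^{19/64}.
\end{cases}
\end{equation}
\end{theorem}

Together with Good's mean square estimate \cite{Good}, this bounds the third and fourth moments of $|L(1/2+it,f)|$ by $T^{39/32+\varepsilon}$ and $T^{127/88+\varepsilon}$. Interpolation with the sixth moment gives only the exponents $5/4$ and $3/2$. The closest earlier result is that of de Faveri and Pandey \cite{dFP}. For $\zeta^2$ in place of $L(s,f)$ they proved $|W|\ll T^{24/17+\varepsilon}V^{-64/17}$ when $T^{7/30}\le V\le T^{5/19}$. Their starting point, the short second moment of $\zeta$, is not available for cusp forms.

The proof of Theorem \ref{main2} begins with Jutila's Farey dissection \cite{JutilaTata}, which we apply to the boundary distribution of $f$ (cf.\ Miller and Schmid \cite{MS}). As in the Bombieri--Iwaniec method \cite{BI}, two Farey arcs interact through a matrix of $\mathrm{SL}(2,\mathbb Z)$. Each matrix contributes an oscillating bilinear form on $W\times W$, and estimating these forms trivially recovers the sixth moment. Guth and Maynard \cite{GM} and de Faveri and Pandey \cite{dFP} found cancellation in related forms by means of additive energy. We use the curvature of the phase instead, together with a theorem of Jutila that keeps $W$ from clustering.

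We do not prove \eqref{DH} for any $1/2<\sigma\le3/4$. The obstacle is the count of class-I zeros, for which the Hal\'asz--Montgomery inequality gives nothing in that range even under \eqref{LH}. We can, however, remove the dependence of Pintz's range on \cite{RH}.

\begin{theorem}\label{main3}
The bound \eqref{DH} holds for each $3/4<\sigma<1$, independently of \eqref{LH}.
\end{theorem}

Section \ref{zd} recalls zero detection and treats the class-I zeros. Section \ref{bil} contains the bilinear estimates. Theorems \ref{main2} and \ref{main1} are proved in Section \ref{lv}, and Theorem \ref{main3} in Appendix \ref{app}.

We write $e(x)=e^{2\pi ix}$, and $A\lessapprox B$ if $A\ll_\varepsilon T^\varepsilon B$ for every $\varepsilon>0$. Implied constants may depend on $f$, $\sigma$ and the small fixed numbers $\delta,\eta$, and $T$ is large. A set is \emph{well-spaced} if its points are at least $1$ apart. A function has \emph{bounded derivatives} if it and its derivatives of each order are bounded uniformly in all parameters. Stationary and non-stationary phase are used in the forms \cite[Thms.~7.7.1 and 7.7.5]{HorBook}.

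\section{The zero-detection method}\label{zd}

\begin{lemma}\label{detect}
Let $1/2<\sigma<1$, let $\delta>0$ be small, and let $T^{1/2}\le Y\le T$. There are well-spaced sets $W_1,W_2\subset[T/2,4T]$, a length $Y^{1/2}\le N\lessapprox Y$ and coefficients $|b_n|\le1$ such that
\begin{gather*}
N_f(\sigma,2T)-N_f(\sigma,T)\ll T^\delta(|W_1|+|W_2|),\\
\Big|\sum_{N<n\le2N}b_nn^{-it}\Big|\ge N^\sigma T^{-\delta}\ \ (t\in W_1),\qquad
|L(\tfrac12+it,f)|\ge Y^{\sigma-1/2}T^{-\delta}\ \ (t\in W_2).
\end{gather*}
\end{lemma}

\begin{proof}
Let $\sum c_nn^{-s}$ be the product of $L(s,f)$ and the terms $n\le T^\delta$ of the Dirichlet series of $1/L(s,f)$. Deligne's bound gives $c_n\ll n^\varepsilon$. By the standard argument in \cite[Section~2]{CDV}, a zero $\rho=\beta+it$ with $\beta\ge\sigma$ and $T\le t\le2T$ satisfies one of
\[
\Big|\sum_{T^\delta<n\le Y\log^2Y}\frac{c_ne^{-n/Y}}{n^{\rho}}\Big|\gg1,\qquad
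\max_{|u|\le\log^2T}|L(\tfrac12+it+iu,f)|\gtrapprox Y^{\sigma-1/2}T^{-\delta/2}.
\]
The second alternative (class II) supplies $W_2$.

In the first alternative (class I), some piece $M<n\le2M$ of the sum is $\gg1/\log T$. Express $(n/M)^{-\beta}$ on this range as a rapidly convergent Fourier integral in $\log n$. This yields $|u|\le T^{\delta/2}$ for which the same piece of $\sum c_ne^{-n/Y}n^{-i(t+u)}$ is $\gg M^\sigma/\log T$. Raise it to a power $k\ll1$ with $Y^{1/2}\le M^k\le Y\log^2Y$, split dyadically, and normalize the coefficients. Only $O(\log T)$ polynomials arise, and we keep the one that detects the most zeros. Since a unit interval contains $O(\log T)$ ordinates, we can pass to well-spaced subsets within the stated loss.
\end{proof}

\subsection{The contribution of the class-I zeros}
Suppose that \eqref{LH} holds and $\sigma>3/4$. Mellin inversion gives
\[
\sum_{n\ge1}(e^{-n/2N}-e^{-n/N})n^{iu}\lessapprox Ne^{-|u|}+N^{1/2},\qquad |u|\le4T.
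\]
By the Hal\'asz--Montgomery inequality (see \cite[Section~3]{CDV}),
\[
|W_1|^2N^{2\sigma}T^{-2\delta}\lessapprox N^2|W_1|+N^{3/2}|W_1|^2 .
\]
For small $\delta$ the last term can be absorbed on the left, so
\begin{equation}\label{classI}
|W_1|\lessapprox Y^{2-2\sigma}T^{2\delta}.
\end{equation}

\section{Bilinear estimates}\label{bil}

Let $I,I'$ be intervals of length $\asymp1$, and let $P,Z\ge1$. Let $\mathcal A\subset I$ and $\mathcal A'\subset I'$ have at most $R$ elements each, and $O(P)$ elements in any interval of length $Z^{-1/2}$. For a smooth real function $\varphi$ on a neighbourhood of $I\times I'$ of fixed width, put
\[
\B(\varphi)=\sup_{|\alpha_s|,|\beta_{s'}|\le1}\Big|\sum_{s\in\mathcal A}\sum_{s'\in\mathcal A'}\alpha_s\beta_{s'}e^{i\varphi(s,s')}\Big| .
\]
If an amplitude with bounded derivatives is inserted, the sum is still $O(\B(\varphi))$, as one sees by expanding the amplitude in a Fourier series.

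\begin{lemma}\label{bilinear}
\textup{(a)} Suppose $\partial_s\partial_{s'}\varphi=\pm Ze^{\nu g(s,s')}$, where $0<\nu\le1$, $g$ has bounded derivatives and $|g_{ss'}|\gg1$. Then
\[
\B(\varphi)^4\ll R^8\,(P/R)^2\big(Z^{3/4}+\nu^{-1/2}Z^{1/2}\big)(\log2Z)^2 .
\]
\textup{(b)} Let $M\ge1$. Suppose $\partial_s\partial_{s'}\varphi_m=\pm Zk(m/M,s,s')$, where $-\partial_xk\asymp\partial_x^2k\asymp1$ for $1\le x\le2$. Then
\[
\frac1M\sum_{M<m\le2M}\B(\varphi_m)^4\ll R^8\big(P/R+(P/R)^{1/2}Z^{1/4}M^{-1/2}\big)(\log2Z)^2 .
\]
\end{lemma}

\begin{proof}
We may take $R=\max(|\mathcal A|,|\mathcal A'|)$, so that $R\ll PZ^{1/2}$. Let $\theta_0$ be a small constant and $0<\theta\le\theta_0$. In (a) we also require $\nu\theta^2\le Z^{-1/2}$. We show that, apart from the factor $(\log2Z)^2$, the two left-hand sides are respectively
\begin{equation}\label{thetabounds}
\ll R^6P^2\theta^{-1}\nu^{-1/2}Z^{1/2}\qquad\text{and}\qquad
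\ll R^7P\theta^{-1}+R^8\theta Z^{1/2}M^{-1}.
\end{equation}
The choices $\theta=\theta_0\min(1,\nu^{-1/2}Z^{-1/4})$ and $\theta=\theta_0\min(1,(PM/R)^{1/2}Z^{-1/4})$ then give the lemma. Both bounds are trivial if $\theta R<1$, so let $r=\theta R\ge1$.

\emph{Differencing.} Cut each set into $O(1/\theta)$ blocks, each of diameter at most $\theta$ and with at most $r$ elements. Apply H\"older's inequality to the sum over pairs of blocks, and then Cauchy--Schwarz twice within each pair. This gives
\begin{equation}\label{box}
\B(\varphi)^4\ll R^4\theta^{-2}\,\mathcal C,\qquad
\mathcal C=\sum_{(s_1,s_2)}\sum_{(s_1',s_2')}\exp\Big(i\int_{s_1}^{s_2}\!\!\int_{s_1'}^{s_2'}\partial_s\partial_{s'}\varphi\Big),
\end{equation}
where $s_1,s_2$ lie in a common block of $\mathcal A$, and $s_1',s_2'$ in a common block of $\mathcal A'$.

An interval of length $h$ contains $O(n(h))$ points of a block, where
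\[
n(h)=\min\big(r,P(1+hZ^{1/2})\big).
\]
Using $r$ for the larger of $h,h'$ and the other bound for the smaller, we get
\begin{equation}\label{nn}
n(h)n(h')\ll Pr(1+hh'Z)^{1/2}.
\end{equation}
Sort the pairs $(s_1,s_2)$ into classes $h/2<\pm(s_2-s_1)\le h$ with $h=2^{-j}\theta>1/Z$, and one last class $|s_2-s_1|\le h$ with $h\le1/Z$. Each class has $O(Rn(h))$ members. Do the same for $(s_1',s_2')$, with parameter $h'$. There are $O((\log2Z)^2)$ pairs of classes. Fix one, call its contribution $\mathcal C'$, and put $\lambda=hh'Z$. If $\lambda\le1$, then $\mathcal C'\ll R^2Pr$ by \eqref{nn}, which suffices for both bounds in \eqref{thetabounds}. So let $\lambda>1$.

\emph{Proof of} (b). As a function of $m$, the phase in \eqref{box} has first derivative of size $\lambda/M$ and second derivative of size $\lambda/M^2$. Use the Kusmin--Landau inequality if $\lambda/M$ is small, and van der Corput's second derivative test otherwise. The mean over $m$ of each term is then $\ll\lambda^{-1}+\lambda^{1/2}/M$. By \eqref{nn} and $\lambda\le\theta^2Z$, the mean of $\mathcal C'$ is
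\[
\ll R^2Pr+R^2r^2\theta Z^{1/2}M^{-1},
\]
which gives the second bound in \eqref{thetabounds}.

\emph{Proof of} (a). We use an anisotropic form of H\"ormander's $L^2$ argument \cite{Hor}. Write $(s_1,s_2)=(s,s\pm hp)$ and $(s_1',s_2')=(s',s'\pm h'p')$ with $p,p'\in(1/2,1]$. The phase is $\pm\lambda\Psi$, where
\[
\Psi=pp'G(s,s')+\nu\theta E(s,p,s',p'),\qquad G=e^{\nu g},
\]
and $E$ has bounded derivatives. Let $\Delta$ denote the difference between the values at two points $(s,p)$ and $(\tilde s,\tilde p)$, and put $\varrho=|\Delta p|+\nu|\Delta s|$. All derivatives of $\Delta\Psi$ in $(s',p')$ are $O(\varrho)$, and
\[
\partial_{p'}\Delta\Psi=\Delta(pG)+O(\theta\varrho),\qquad
\partial_{s'}\Delta\Psi=\nu p'\Delta(pGg_{s'})+O(\theta\varrho).
\]
Since $pG\asymp1$ and $|g_{ss'}|\gg1$, we have
\[
|\Delta s|\ll|\Delta g_{s'}|\ll|\Delta(pG)|+|\Delta(pGg_{s'})|,\qquad
|\Delta p|\ll|\Delta(pG)|+\nu|\Delta s| .
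\]
Hence $|\nabla_{s',p'}\Delta\Psi|\gg\varrho$ if $\theta_0$ is small. The integral of $e^{\pm i\lambda\Delta\Psi}$ against a fixed smooth majorant of $I'\times[1/2,1]$ is therefore $O((1+\lambda\varrho)^{-3})$.

Tile $I\times[1/2,1]$ and $I'\times[1/2,1]$ by cells with sides $\asymp(1+\lambda\nu)^{-1}$ and $\asymp\lambda^{-1}$. As $\lambda\nu\le Z^{1/2}$, a cell contains $O(\mu)$ members of the first class, respectively $O(\mu')$ of the second, where
\[
\mu=\frac{PZ^{1/2}}{1+\lambda\nu}\,n(h/\lambda),\qquad
\mu'=\frac{PZ^{1/2}}{1+\lambda\nu}\,n(h'/\lambda).
\]
Let $F(s',p')=\sum_{(s,p)}e^{\pm i\lambda\Psi}$. Expanding the square gives $\iint|F|^2\ll\mu Rn(h)$. The same bound holds after applying $(1+\lambda\nu)^{-1}\partial_{s'}$, or $\lambda^{-1}\partial_{p'}$, or both, because this only inserts amplitudes with bounded derivatives. Sobolev's inequality on each cell now gives
\[
\sum_{(s',p')}|F(s',p')|^2\ll\lambda(1+\lambda\nu)\mu\mu'Rn(h).
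\]
By Cauchy--Schwarz and two applications of \eqref{nn},
\[
|\mathcal C'|^2\ll R^2P^2Z\,\frac{\lambda}{1+\lambda\nu}\cdot n(h)n(h'/\lambda)\cdot n(h')n(h/\lambda)\ll R^2P^4r^2Z\nu^{-1}.
\]
With \eqref{box}, this is the first bound in \eqref{thetabounds}.
\end{proof}

\section{Large values on the critical line}\label{lv}

\subsection{Lemmas on $L(s,f)$}
We need Jutila's analogue for cusp forms \cite{Jutila89,Jutila91} of Iwaniec's theorem \cite{Iw} on the fourth moment of $\zeta$ in short intervals; see also \cite[Section~1.1]{dFP}.

\begin{lemma}[Jutila]\label{short}
Let $T^{1/2}\le H\le T^{2/3}$, and let $I_1,\dots,I_J\subset[T,2T]$ be disjoint intervals of length $H$. Then
\[
\sum_{j\le J}\int_{I_j}|L(\tfrac12+it,f)|^2\dd t\lessapprox JH+(JT)^{2/3}.
\]
\end{lemma}

The same bound holds for the sum of $|L(1/2+it,f)|^2$ over well-spaced points of these intervals, by the standard inequality
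\[
|L(\tfrac12+it,f)|^2\lessapprox1+\int_{|u|\le\log^2T}|L(\tfrac12+it+iu,f)|^2\dd u .
\]

Fix a smooth real $w_0$ supported in $[1/2,2]$ with $w_0(y)=w_0(1/y)$ and $\sum_{j\in\mathbb Z}w_0(2^jy)=1$. For $t\in[T,2T]$, the approximate functional equation \cite{Harcos} gives
\begin{equation}\label{afe}
L(\tfrac12+it,f)\ll1+\sum_K|S_K(t)|,\qquad
S_K(t)=\sum_n\frac{\lambda_f(n)}{n^{1/2-it}}\,w_0\Big(\frac t{2\pi nK}\Big),
\end{equation}
where $K$ runs over the numbers $2^{j+1/2}\in[1,T]$. Put $w(y)=y^{\kappa/2-1}w_0(y)$. For $u\in C_c^\infty(\mathbb R)$, define
\[
\Lambda(u)=\sum_{n\ge1}\lambda_f(n)n^{(\kappa-1)/2}\int u(x)e(nx)\dd x,\qquad
u^\sharp(x)=\sum_{b\in\mathbb Z}u(x+b).
\]
Norms of $u^\sharp$ are taken on $[0,1]$.

\begin{lemma}\label{functional}
\textup{(i)} Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}(2,\mathbb Z)$, with $cx+d\ne0$ on the support of $u$. Define $u^\gamma$ by $u^\gamma(\gamma x)=(cx+d)^{2-\kappa}u(x)$. Then $\Lambda(u^\gamma)=\Lambda(u)$.

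\textup{(ii)} Let $1\le Y\ll T$, and suppose $\|u^{(j)}\|_{L^1(\mathbb R)}\ll_jT^BY^j$ for a fixed $B$ and all $j\ge0$. Then $\Lambda(u)\lessapprox Y^{\kappa/2}\|u^\sharp\|_1+T^{-1}$.

\textup{(iii)} Let $N=T/K$ and $t\in[T,2T]$. There is $\vartheta_t$ with $|\vartheta_t|\asymp1$ such that
\[
\Lambda\big(w(x/K)x^{-it}\big)=\vartheta_t(KN^{\kappa-1})^{1/2}\big(S_K(t)+O(1)\big).
\]
\end{lemma}

\begin{proof}
(i) We have $\Lambda(u)=\lim_{y\to0^+}\int f(x+iy)u(x)\dd x$. Extend $u$ to a smooth function $\tilde u$ on $\mathbb C$, supported close to the support of $u$, with $\bar\partial\tilde u$ vanishing to infinite order on $\mathbb R$. Since $f(x+iy)\ll y^{-\kappa/2}$, Stokes' theorem shows that $\Lambda(u)$ is the integral of $\mathrm d(f\tilde u\dd z)$ over the upper half-plane. The function $\tilde u^\gamma$ is an extension of $u^\gamma$ of the same kind. By modularity, $\gamma$ pulls $f\tilde u^\gamma\dd z$ back to $f\tilde u\dd z$.

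(ii) The terms $n>YT^\varepsilon$ are negligible by partial integration. For the others use Wilton's bound $\sum_{n\le y}\lambda_f(n)n^{(\kappa-1)/2}e(nx)\ll y^{\kappa/2}\log2y$ \cite[Thm.~5.3]{IwTopics}.

(iii) The terms are negligible unless $n\asymp N$. In that range put $y_0=t/(2\pi nK)$. Stationary phase evaluates the integral as
\[
K(2\pi/t)^{1/2}e^{i(t+\pi/4)}(2\pi n/t)^{it}y_0^{\kappa/2}w_0(y_0)+O(KT^{-3/2}),
\]
and we sum over $n$.
\end{proof}

\subsection{Removal of clusters}
We begin the proof of Theorem \ref{main2}. If $V\le T^{7/32}$, then $X\ge T$ and Good's mean square estimate \cite{Good} suffices. The case $V>T^{1/3}$ follows from the case $V=T^{1/3}$ and Good's bound $L(1/2+it,f)\lessapprox T^{1/3}$. So let $T^{7/32}\le V\le T^{1/3}$, and put
\[
H=TX^{-1/2},\qquad P_0=HV^{-2}.
\]
The three cases of \eqref{defX} become
\begin{equation}\label{P0}
P_0^4=\begin{cases}
X^{9/4}T^{-2},& T^{10/11}\le X\le T,\\
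\min\big((T/X)^{1/2},\,X^{3/2}T^{-1}\big),& T^{2/3}\le X\le T^{10/11}.
\end{cases}
\end{equation}
In particular $P_0\ge1$. Fix $0<\eta<1/100$. We suppose that $|W|\ge3T^\eta XV^{-2}$ and derive a contradiction for large $T$.

Cut $[T,2T]$ into intervals of length $H$, and call an interval crowded if it contains more than $P_1=T^{\eta/10}P_0$ points of $W$. If the crowded intervals contain $R'$ points in all, there are at most $R'/P_1$ of them. Lemma \ref{short} then gives
\[
R'V^2\lessapprox T^{-\eta/10}R'V^2+(R'T/P_0)^{2/3},
\]
so $R'\lessapprox T^2P_0^{-2}V^{-6}=XV^{-2}$. Delete these points, and keep exactly $R=\lceil T^\eta XV^{-2}\rceil$ of the others. The new set, still called $W$, satisfies
\begin{equation}\label{spread}
|W\cap I|\ll P_1(1+|I|/H)\ \text{ for all intervals }I,\qquad
P_1/R\le T^{-9\eta/10}\,TX^{-3/2}.
\end{equation}

By \eqref{afe}, some $K$ has $\sum_{t\in W}|S_K(t)|\gg RV/\log T$. Put $N=T/K$. By Lemma \ref{functional}(iii) there are $|\alpha_t|=1$ such that
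\begin{equation}\label{lower}
R^2V^2\lessapprox\frac{|\Lambda(v)|^2}{KN^{\kappa-1}},\qquad
v(x)=w(x/K)U(x),\qquad U(x)=\sum_{t\in W}\alpha_tx^{-it}.
\end{equation}
We have $v^{(j)}\ll_jRN^j$. As $W$ is well-spaced,
\begin{equation}\label{meanU}
\int_{K/2}^{2K}|U(x)|^2\dd x\ll KR .
\end{equation}

\subsection{The contribution of the translations}
We claim that
\begin{equation}\label{transl}
NK^{-1}\|v^\sharp\|_2^2\lessapprox NR+T^{-\eta/10}R^2V^2 .
\end{equation}
Write $\|v^\sharp\|_2^2=\sum_{|b|\le2K}\int v(x)\overline{v(x+b)}\dd x$. The term $b=0$ is covered by \eqref{meanU}. For $b\ne0$, put $\beta=b/K$ and $Z=|b|N$. The term is
\[
K\sum_{t,t'\in W}\alpha_t\overline{\alpha_{t'}}K^{i(t'-t)}\int w(y)w(y+\beta)y^{-it}(y+\beta)^{it'}\dd y .
\]
The derivative of the phase is $((t'-t)y-t\beta)/(y(y+\beta))$. So the integral is $O(Z^{-3/2})$ unless $y_0=t\beta/(t'-t)$ lies in $[1/4,4]$, which forces $|t-t'|\asymp Z$.

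Cut $[T,2T]$ into intervals whose length is a small constant times $Z$. Each interacts with $O(1)$ others. On an interacting pair, stationary phase evaluates the integral as $Z^{-1/2}e^{i\varphi(t,t')}$ times an amplitude, with error $O(Z^{-3/2})$. The amplitude has bounded derivatives in $s=t/Z$ and $s'=t'/Z$. Since $\partial_t\varphi=-\log y_0$, we have $\partial_s\partial_{s'}\varphi=Z/(s'-s)$.

Thus Lemma \ref{bilinear}(a) applies with $\nu=1$ and $g=-\log|s'-s|$. We may take $P=P_1$, because $Z^{1/2}\ll H$. A pair of intervals containing $R_1$ points of $W$ therefore has $\B(\varphi)\lessapprox R_1^{3/2}P_1^{1/2}T^{3/16}$, and trivially $\B(\varphi)\le R_1^2$. Summing over the pairs and over $b$ gives
\[
NK^{-1}\|v^\sharp\|_2^2\lessapprox NR+R^2+R^2T^{1/2}\min\big(1,(P_1/R)^{1/2}T^{3/16}\big).
\]
If $X\le T^{10/11}$, then $V^2\ge T^{47/88}\ge T^{1/2+\eta}$, and \eqref{transl} follows. Otherwise $V^2=T^{3/2}X^{-17/16}$, and by \eqref{spread} the last term is at most $T^{-\eta/10}R^2V^2(X/T)^{5/16}$. This proves \eqref{transl}.

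If $N\le X$, then \eqref{lower}, Lemma \ref{functional}(ii) and \eqref{transl} give
\begin{equation}\label{contra}
R^2V^2\lessapprox XR+T^{-\eta/10}R^2V^2 .
\end{equation}
This is impossible, since $XR\le T^{-\eta}R^2V^2$. It remains to prove \eqref{contra} when $N>X$.

\subsection{The Farey dissection}
Put $Q=(N/X)^{1/2}$. Let $\ell$ run over the linear forms $\ell(x)=qx-p$ with coprime integers $p,q$ and $1\le q\le Q$. For each $\ell$ choose $\gamma_\ell\in\mathrm{SL}(2,\mathbb Z)$ with bottom row $(q,-p)$. Fix a smooth $\psi\ge0$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and set
\[
\omega_\ell(x)=\frac{\psi(Q\ell(x))}{\sum_{\ell'}\psi(Q\ell'(x))}.
\]
The denominator is at least $1$ by Dirichlet's approximation theorem. It has $O(1)$ nonzero terms, since these correspond to primitive lattice points in a parallelogram of area $4$ containing the origin. So the $\omega_\ell$ form a partition of unity with $\omega_\ell^{(j)}\ll_jQ^{2j}$.

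Let $\xi$ run over the numbers $2^{1-j}/Q\ge N^{-1/2}$ with $j\ge0$, and put
\[
\chi_{\ell,\xi}(x)=\omega_\ell(x)\big(\psi(\ell(x)/\xi)-\psi(2\ell(x)/\xi)\big).
\]
This function is supported where $\xi/2\le|\ell(x)|\le2\xi$. Its $j$th derivative is $O_j(C^j)$, where
\begin{equation}\label{defC}
C=Q/\xi\le NX^{-1/2}.
\end{equation}
The remainder $v_0=v(1-\sum_{\ell,\xi}\chi_{\ell,\xi})$ is supported where some $|\ell(x)|\le2N^{-1/2}$, a set of measure $O(KX^{-1/2})$. By Lemma \ref{functional}(ii) with $Y=N$,
\[
\frac{|\Lambda(v_0)|^2}{KN^{\kappa-1}}\lessapprox R^2T/X .
\]
This is acceptable for \eqref{contra}, since $T/X\le T^{1/3}$ and $V^2\ge T^{7/16}$.

There are $O(\log T)$ values of $\xi$, so we fix one and write $\chi_\ell=\chi_{\ell,\xi}$. Put $u=\sum_\ell(v\chi_\ell)^{\gamma_\ell}$. By Lemma \ref{functional}(i), $\Lambda(v\sum_\ell\chi_\ell)=\Lambda(u)$. Differentiation with respect to $\gamma_\ell x$ is $\ell(x)^2\,\mathrm d/\mathrm dx$, so Lemma \ref{functional}(ii) applies to $u$ with $Y=\xi^2N\le4X$. We bound $\|u^\sharp\|_1$ by $\|u^\sharp\|_2$ and expand
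\[
\|u^\sharp\|_2^2=\sum_{\ell_1,\ell_2}\sum_{h\in\mathbb Z}\int(v\chi_{\ell_1})^{\gamma_{\ell_1}}(y)\,\overline{(v\chi_{\ell_2})^{\gamma_{\ell_2}}(y+h)}\dd y .
\]
Substitute $y=\gamma_{\ell_1}x$, and group the terms according to
\[
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\pm\gamma_{\ell_2}^{-1}\begin{pmatrix}1&h\\0&1\end{pmatrix}\gamma_{\ell_1}\in\mathrm{PSL}(2,\mathbb Z),\qquad c\ge0 .
\]
We obtain
\begin{equation}\label{gram}
\frac{|\Lambda(u)|^2}{KN^{\kappa-1}}\lessapprox1+\frac{\xi^2N}K\sum_\gamma I_\gamma,\qquad
I_\gamma=\int A_\gamma(x)U(x)\overline{U(\gamma x)}\dd x,
\end{equation}
where
\[
A_\gamma(x)=w\Big(\frac xK\Big)w\Big(\frac{\gamma x}K\Big)\sum_{(\ell_1,\ell_2,h)\mapsto\gamma}\chi_{\ell_1}(x)\chi_{\ell_2}(\gamma x)\Big(\frac{\ell_1(x)}\xi\Big)^{-\kappa}\Big(\frac{\ell_2(\gamma x)}\xi\Big)^{2-\kappa}.
\]
Here $\gamma$ and $\ell_1$ determine $\ell_2$ and $h$, so for each $x$ the sum has $O(1)$ nonzero terms. We also have $\ell_1(x)=\pm(cx+d)\ell_2(\gamma x)$. This identity and its derivative show that, on the support of $A_\gamma$,
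\begin{equation}\label{support}
x,\gamma x\in[K/2,2K],\qquad\tfrac14\le|cx+d|\le4,\qquad c\ll C .
\end{equation}
It follows that $A_\gamma^{(j)}\ll_jC^j$. Moreover $d=-cx+O(1)$ and $a=c\,\gamma x+O(1)$.

If $c=0$, then $\gamma x=x+b$ and $\ell_1(x)=\ell_2(x+b)$. These terms add up to
\[
\int_0^1|v^\sharp(x)|^2\sum_\ell\chi_\ell(x)^2(\ell(x)/\xi)^{2-2\kappa}\dd x\ll\|v^\sharp\|_2^2,
\]
because the sum over $\ell$ is bounded and has period $1$. Their contribution to \eqref{gram} is acceptable by \eqref{transl}.

Let $c_0$ be a large constant. Only $O(1)$ matrices with $1\le c\le c_0/K$ occur. Each has $I_\gamma\ll KR$ by \eqref{meanU} and Cauchy--Schwarz, so together they contribute $O(XR)$.

\subsection{The contribution of the remaining matrices}
Now let $cK>c_0$, so that $a\asymp-d\asymp cK$. Put $m=-ad$, which is large. As $bc=-m-1$, each $m$ comes from $\lessapprox1$ matrices. We may restrict to a dyadic range $M<m\le2M$. Put
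\[
Z=TM^{-1/2},\qquad D=\max(X/Z,Z/X).
\]
By \eqref{defC} and \eqref{support}, $M^{1/2}\ll CK\le H$. Hence $Z\gg X^{1/2}$, and
\begin{equation}\label{xiQ}
\xi Q=Q^2/C\ll\min(1,Z/X).
\end{equation}

Mellin inversion gives $A_\gamma(x)=\int\hat A_\gamma(\tau)x^{-i\tau}\dd\tau$. The support of $A_\gamma$ has measure $O(1/c)$, so
\[
\hat A_\gamma(\tau)\ll_jM^{-1/2}\big(1+|\tau|/(CK)\big)^{-j}.
\]
As $CK\le T^{2/3}$, the range $|\tau|>T^{3/4}$ is negligible. Substitute $z=(cx+d)\sqrt{a/|d|}$, so that
\[
x=\frac{|d|}c\Big(1+\frac z{\sqrt m}\Big),\qquad
\gamma x=\frac ac\Big(1-\frac1{z\sqrt m}\Big),\qquad
\frac{\mathrm dx}{\mathrm dz}\asymp\frac K{\sqrt M}.
\]
Fix $\omega\in C_c^\infty(\mathbb R\setminus\{0\})$ equal to $1$ for all $z$ allowed by \eqref{support}. Then
\begin{equation}\label{Igamma}
I_\gamma\ll\frac K{\sqrt M}\int|\hat A_\gamma(\tau)|\,\Big|\sum_{t,t'\in W}\alpha_t\Big(\frac{|d|}c\Big)^{-it}\overline{\alpha_{t'}}\Big(\frac ac\Big)^{it'}J_m(t+\tau,t')\Big|\dd\tau,
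\end{equation}
where
\[
J_m(t,t')=\int\omega(z)\Big(1+\frac z{\sqrt m}\Big)^{-it}\Big(1-\frac1{z\sqrt m}\Big)^{it'}\dd z .
\]

The phase of $J_m$, multiplied by $\sqrt m/T$, differs from $-(tz+t'/z)/T$ by $O(m^{-1/2})$, and the same is true of its derivatives. It therefore has exactly two critical points $z_\pm$, which are nondegenerate and close to $\pm\sqrt{t'/t}$. They are the roots of
\begin{equation}\label{quadratic}
t\sqrt m\,z^2-(t+t')z-t'\sqrt m=0 .
\end{equation}
Let $\varphi_m^\pm$ be the critical values. By stationary phase,
\[
J_m(t,t')=Z^{-1/2}\sum_\pm a_m^\pm(t/T,t'/T)\,e^{i\varphi_m^\pm}+O(Z^{-3/2}),
\]
where the $a_m^\pm$ have bounded derivatives. We have $\partial_t\varphi_m^\pm=-\log(1+z_\pm/\sqrt m)$. Differentiating \eqref{quadratic} with respect to $t'$ then gives
\[
\partial_t\partial_{t'}\varphi_m^\pm=\mp\big((t+t')^2+4mtt'\big)^{-1/2}.
\]
In the variables $s=\sqrt{t/T}$ and $s'=\sqrt{t'/T}$, this reads
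\[
\partial_s\partial_{s'}\varphi_m^\pm=\mp\frac{2T}{\sqrt{m+\phi(s,s')}},\qquad
\phi(s,s')=\frac14\Big(\frac s{s'}+\frac{s'}s\Big)^2 .
\]

Both parts of Lemma \ref{bilinear} apply. In (b), take $k=2(x+\phi/M)^{-1/2}$. In (a), use $2T/\sqrt m\asymp Z$ in place of $Z$, with $\nu=1/m\asymp Z^2/T^2$ and $g=-\frac m2\log(1+\phi/m)$. Then
\[
g_{ss'}=\frac12\Big(\frac s{s'^3}+\frac{s'}{s^3}\Big)+O(1/m)\gg1 .
\]
The sets are $\mathcal A=\{\sqrt{(t+\tau)/T}:t\in W\}$ and $\mathcal A'=\{\sqrt{t/T}:t\in W\}$. By \eqref{spread} we may take $P=P_1\max(1,X/Z)^{1/2}$. Inserting the bound for $P_1/R$ from \eqref{spread}, we find, uniformly for $|\tau|\le T^{3/4}$,
\[
\frac1M\sum_{M<m\le2M}\B(\varphi_m^\pm)^4\lessapprox T^{-2\eta/5}D^2R^8
\min\Big(\frac{T^2}{X^{9/4}}+\frac{T^3}{X^{7/2}},\ \frac T{X^{3/2}}+\frac{X^{1/2}}{T^{1/2}}\Big).
\]
By \eqref{P0} the minimum is $O(P_0^{-4})$: use the first entry if $X\ge T^{10/11}$, and the second otherwise. By H\"older's inequality, the mean of $\B(\varphi_m^\pm)$ is $\lessapprox T^{-\eta/10}D^{1/2}R^2/P_0$.

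Now sum \eqref{Igamma} over $\gamma$. The contribution of our dyadic range to \eqref{gram} is
\[
\lessapprox\frac{\xi^2N}K\cdot M\cdot\frac K{\sqrt M}\cdot\frac{CK}{\sqrt M}\cdot Z^{-1/2}\,\Big(T^{-\eta/10}D^{1/2}\frac{R^2}{P_0}+\frac{R^2}Z\Big).
\]
The factor before the parenthesis equals $\xi QTZ^{-1/2}$, which is $O(HD^{-1/2})$ by \eqref{xiQ}. Since $H=P_0V^2$ and $H/Z\ll T/X$, the contribution is
\[
\lessapprox T^{-\eta/10}R^2V^2+R^2T/X .
\]
This establishes \eqref{contra} for $N>X$ and completes the proof of Theorem \ref{main2}. \qed

\subsection{Proof of Theorem \ref{main1}}
Apply Lemma \ref{detect} with $Y=T^{A(\sigma)/2}$, and put $V=Y^{\sigma-1/2}$. The three ranges of $\sigma$ correspond to the three ranges of $V$ in \eqref{defX}, and in each of them $X=Y$. Use Theorem \ref{main2} with $VT^{-\delta}$ on each dyadic part of $[T/2,4T]$. It gives
\[
|W_2|\lessapprox T^{O(\delta)}YV^{-2}=T^{O(\delta)}Y^{2-2\sigma}.
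\]
By \eqref{classI} the same bound holds for $|W_1|$. We take $\delta$ small in terms of $\varepsilon$ and $\sigma$, and sum over dyadic ranges of $T$. \qed

\appendix
\section{The density hypothesis without the Lindel\"of bound}\label{app}

\subsection{A large value estimate}
The argument uses the majorant and reflection principles for double zeta sums of Jutila \cite{Jutila77} and Heath-Brown \cite{HB}. The term $T^{1/2}N^3V^{-4}$ below also occurs, together with further terms, in \cite{GM}.

\begin{lemma}\label{poly}
Let $\delta>0$, $1\le N\le T^2$, and $F(t)=\sum_{N<n\le2N}b_nn^{it}$ with $|b_n|\le1$. Suppose that $|F(t)|\ge V\ge N^{3/4}T^\delta$ on a well-spaced set $W$ of diameter at most $T$. Then
\[
|W|\lessapprox N^2V^{-2}+T^{1/2}N^3V^{-4}.
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. At the cost of a factor $O(T^\varepsilon)$ we may assume that the points of $W$ are $T^\varepsilon$ apart. Put $R=|W|$ and $E(x)=\sum_{t\in W}x^{it}$. For $L\ge1$, put
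\[
S(L)=\sum_{t,t'\in W}\Big|\sum_{q\le L}q^{-1/2+i(t-t')}\Big|^2=\sum_{q,q'\le L}\frac{|E(q/q')|^2}{\sqrt{qq'}}\ge R^2 .
\]
The second expression shows that inserting coefficients of modulus at most $1$ in the sum over $q$ cannot increase $S(L)$.

Split the sum over $q$ into ranges $2^{-j-1}L<q\le2^{-j}L$, and separate them by Cauchy--Schwarz. In the $j$th range, multiply $q$ and $q'$ by each integer in $(2^{j-1},2^j]$. The divisor bound gives
\begin{equation}\label{dyadicS}
S(L)\lessapprox L^{-1}\sum_{L/4<q,q'\le L}|E(q/q')|^2 .
\end{equation}

Let $\alpha_t=V/F(t)$, so that $|\alpha_t|\le1$, and let $E_1(x)=\sum_{t\in W}\alpha_tx^{it}$. Then $VE(x)=\sum_nb_nE_1(nx)$, and so $V^2|E(x)|^2\ll N\sum_n|E_1(nx)|^2$. Insert this in \eqref{dyadicS} and collect the terms with $nq=k$. With a fixed smooth majorant $w_1\ge0$ of $[1/4,2]$, compactly supported in $(0,\infty)$, we get
\begin{align}
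V^2S(L)&\lessapprox\frac NL\sum_{L/4<q'\le L}\sum_kw_1\Big(\frac k{NL}\Big)|E_1(k/q')|^2\notag\\
&=\frac NL\sum_{t,t'\in W}\alpha_t\overline{\alpha_{t'}}\sum_{L/4<q'\le L}q'^{\,-i(t-t')}\sum_kw_1\Big(\frac k{NL}\Big)k^{i(t-t')}.\label{amp}
\end{align}
The terms $t=t'$ contribute $O(N^2LR)$.

Let $K=\max(1,T^{1+\varepsilon}/N)$, and suppose that $LL^*=K$ with $L,L^*\ge1$. For $T^\varepsilon\le|u|\le T$ we have
\[
\sum_kw_1\Big(\frac k{NL}\Big)k^{iu}\ll1+(NL)^{1/2}\int\Big|\sum_{q\le L^*}q^{-1/2+i(\tau-u)}\Big|\frac{\mathrm d\tau}{1+\tau^2}.
\]
To see this, write the left side as a Mellin integral of $\zeta(s-iu)$, move far to the left, and apply the functional equation. The pole and the terms $q>L^*$ are negligible. For the other terms, move back to $\Re s=1/2$.

By Cauchy--Schwarz, the terms $t\ne t'$ in \eqref{amp} therefore contribute $O(N^{3/2}S(L)^{1/2}S(L^*)^{1/2})$. With $D=V^4N^{-3}\ge T^{4\delta}$, it follows that
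\[
S(L)\lessapprox N^2V^{-2}RL+D^{-1}S(L^*).
\]
The same inequality holds with $L$ and $L^*$ interchanged. Substitute one into the other, and absorb the term $D^{-2}S(L)$ on the left. This gives
\[
R^2\le S(L)\lessapprox N^2V^{-2}R\,(L+L^*/D).
\]
The choice $L=\max(1,(K/D)^{1/2})$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Apply Lemma \ref{detect} with $Y=T$ and with $\delta$ small in terms of $\sigma-3/4$. Good's mean square estimate gives $|W_2|\lessapprox T^{2-2\sigma+2\delta}$. Since $T^{1/2}\le N\lessapprox T$ and $3-4\sigma<0$, Lemma \ref{poly} gives
\[
|W_1|\lessapprox T^{4\delta}\big(N^{2-2\sigma}+T^{1/2}N^{3-4\sigma}\big)\lessapprox T^{2-2\sigma+4\delta}.
\]
As $\delta$ is arbitrarily small, summing over dyadic ranges of $T$ yields \eqref{DH}. \qed

\end{document}
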